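\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\setlist[enumerate]{label=(\roman*)}

\newtheorem{theorem}{Theorem}
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand*{\PP}{\mathbb{P}}
\newcommand*{\Aff}{\mathbb{A}}
\newcommand*{\FF}{\mathbb{F}}
\newcommand*{\Ocal}{\mathcal{O}}
\newcommand*{\Xcal}{\mathcal{X}}
\newcommand*{\Ucal}{\mathcal{U}}
\newcommand*{\Rcal}{\mathcal{R}}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Hypersurfaces dominated by products of curves]{On hypersurfaces over finite fields \\ dominated by products of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

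\begin{abstract}
Grothendieck asked in 1964 whether every variety is dominated by a product of curves.
Serre found an irregular surface that is not, and Deligne and Schoen showed that very general hypersurfaces of large degree are not either.
The obstruction for hypersurfaces is cohomological and gives nothing over finite fields.
We prove that over any fixed finite field, all but an exponentially small proportion of the smooth hypersurfaces of dimension $n\ge2$ and large degree are not dominated by a product of curves.
We also treat hypersurfaces in arbitrary projective varieties, and we obtain a degree bound over $\overline{\FF}_p$ that does not depend on~$p$.
\end{abstract}

\maketitle

\section{Introduction}

A variety $X$ is \emph{dominated by a product of curves} if there is a dominant rational map $\Gamma_1\times\dots\times\Gamma_s\dashrightarrow X$ over the algebraic closure of the ground field, where the $\Gamma_i$ are curves.
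The map may be inseparable.

In a letter of 1964, Grothendieck suggested that every variety might have this property, with a view to the Weil conjectures.
Serre replied with a counterexample, a surface inside an abelian variety \cite{GS}.
The property has remained of interest over finite fields because it implies the Tate conjecture for divisors \cite{tate}.
It holds for Fermat hypersurfaces \cite{SK}, and hence for smooth hypersurfaces of arbitrarily large degree.
We study the following case of Grothendieck's question.

\begin{question}\label{qu}
Let $n\ge2$. Is every smooth hypersurface $X\subset\PP^{n+1}$ over a given finite field dominated by a product of curves? Is this at least true for a positive proportion of them?
\end{question}

\subsection{Known obstructions}
Apart from Serre's example, three kinds of results are relevant.
\begin{enumerate}
\item\label{it:mon} Deligne \cite{deligne} showed that the cohomology of a very general complex surface of large degree in $\PP^3$ cannot be built from that of abelian varieties.
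Schoen \cite{schoen} developed this idea into an obstruction to domination by products, which applies to very general, sufficiently ample hypersurfaces.
\item\label{it:amp} Non-constant maps from a fixed curve to a variety with ample cotangent bundle are rigid (see \cite{MD}).
By Xie's theorem \cite{xie}, this applies in every characteristic to general complete intersections of large multidegree whose codimension is at least their dimension.
\item\label{it:jet} General complex hypersurfaces of large degree carry many jet differentials \cite{DMR,brotbek}, which can play the role of an ample cotangent bundle.
\end{enumerate}
Method \ref{it:mon} does not apply over $\overline{\FF}_p$, where the Tate conjecture predicts that all motives are generated by abelian varieties \cite{milne}.
The cotangent bundle of a smooth hypersurface of dimension $n\ge2$ is never ample.
Spreading out \ref{it:jet} gives information only when $p$ is large in terms of the degree.
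To our knowledge, Question~\ref{qu} has been open for every given finite field.

\subsection{Main results}
We call an irreducible variety $X$ \emph{product-free} if, over the algebraic closure, it has a dense open subset $U$ with the following property:
every rational map $\Gamma_1\times\Gamma_2\dashrightarrow X$ from a product of two curves whose image meets $U$ is independent of one of the two variables.
In dimension at least two, such a variety is not dominated by a product of curves, nor by any product of varieties of smaller dimension (see section~\ref{sect:notation}).

\begin{theorem}\label{thm:main}
Let $Y\subset\PP^m$ be a geometrically integral projective variety of dimension $n+1\ge3$ over $\FF_q$.
Then there exists $c>0$ such that for all large $d$, the forms $F$ of degree $d$ over $\FF_q$ for which
\[ X_F=\bigl(Y\cap\{F=0\}\bigr)_{\mathrm{red}} \]
is geometrically irreducible but not product-free have proportion at most $q^{-cd}$.
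\end{theorem}

As $d\to\infty$, the proportion of $F$ with $X_F$ geometrically irreducible tends to $1$ by \cite{CP}.
If $Y$ is smooth, the proportion of $F$ defining a smooth section has a positive limit by \cite{poonen}.
Hence both parts of Question~\ref{qu} have a negative answer:

\begin{corollary}\label{cor:main}
Fix $q$ and $n\ge2$.
Among the smooth hypersurfaces of degree $d$ in $\PP^{n+1}_{\FF_q}$, the proportion of those dominated by a product of curves tends to $0$ exponentially as $d\to\infty$.
In particular, smooth hypersurfaces over $\FF_q$ that are not dominated by a product of curves exist in every sufficiently large degree.
\end{corollary}

If we do not prescribe the field of definition, one degree bound works in all characteristics.

\begin{theorem}\label{thm:open}
For every $n\ge2$, there exists $d_0(n)$ such that over every algebraically closed field and for every $d\ge d_0(n)$,
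the product-free hypersurfaces of degree $d$ in $\PP^{n+1}$ contain a dense Zariski open subset of the space of all hypersurfaces.
\end{theorem}

Unlike a statement about very general hypersurfaces, this has content over $\overline{\FF}_p$.
We do not determine the smallest possible $d_0(n)$.

\subsection{General observations and notation}\label{sect:notation}
Let $X$ be product-free and let $f\colon T_1\times T_2\dashrightarrow X$ be dominant.
If $f$ depended on both variables, we could find points with $f(a,b)\in U$ and $f(a',b)\ne f(a,b)\ne f(a,b')$.
Irreducible curves through $a,a'$ and through $b,b'$ would then contradict the definition.
So $f$ factors through a projection.
By induction, any product that dominates $X$ has a single factor that dominates $X$.

From now on, $Y\subset\PP^m$ is geometrically integral of dimension $N=n+1\ge3$.
The ground field is finite or algebraically closed, and $k$ denotes its algebraic closure.
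After permuting the coordinates, we may assume that $Y$ meets the standard affine chart, with coordinates $x_1,\dots,x_m$,
and that $x_1,\dots,x_N$ is a separating transcendence basis of its function field.
Then there are polynomials $G_{N+1},\dots,G_m$ vanishing on $Y$ such that
\[ \delta=\det(\partial G_i/\partial x_j)_{i,j>N} \]
does not vanish identically on $Y$.
The open subset $Y^\circ=Y\cap\Aff^m\cap\{\delta\ne0\}$ is \'etale over $\Aff^N$.
We write $\partial^I$ for the Hasse derivatives on $Y^\circ$ with respect to $x_1,\dots,x_N$, and $\partial_i$ for those of order one.
Forms of degree $d$ are identified with polynomials of degree at most $d$ in $x_1,\dots,x_m$.
The letters $C,C_0,C_1$ denote constants depending only on these choices, and the value of $C$ may change from line to line.

Let $x$ be a point of $Y^\circ$ with values in a ring $L$, and let $z=(z_{ij})\in L^{n^2}$, where $2\le i\le N$ and $1\le j\le n$.
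There is a unique jet
\[ \gamma_{x,z}\colon\operatorname{Spec}L[s]/(s^{n+1})\to Y^\circ \]
centred at $x$ whose first $N$ coordinates are
\[ x_1+s \qquad\text{and}\qquad x_i+z_{i1}s+\dots+z_{in}s^n\quad(2\le i\le N) \;. \]

For a tuple $a$ in a field with a non-archimedean absolute value, we put $\|a\|=\max(1,|a_1|,|a_2|,\dots)$.
By $K$ we always mean the function field of a smooth projective curve over $k$.
Its absolute values $|\cdot|_v=\exp(-\ord_v)$ satisfy the product formula, and the height of a tuple is
\[ h(a)=\sum_v\log\|a\|_v \;. \]
It vanishes if and only if $a$ is constant.

\subsection{Proof idea and overview}
Suppose that $\Gamma_1\times\Gamma_2\dashrightarrow X_F$ depends on both variables.
Differentiating along $\Gamma_2$ gives a jet $\gamma_{x,z}$ on $X_F$ over $K=k(\Gamma_1)$ with $h(x)>0$ and $h(z)\le C\cdot h(x)$.
Neither $d$ nor the genera of the curves enter this bound.
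Theorem~\ref{thm:main} therefore rests on the following inequality in the opposite direction.

\begin{proposition}\label{prop:height}
Let $Y$ be defined over $\FF_q$.
Then there exists $c>0$ such that for all large $d$ and all forms $F$ of degree $d$ over $\FF_q$ outside a set of proportion at most $q^{-cd}$,
there is a non-empty open subset $U\subset(X_F\cap Y^\circ)_k$ with the following property.
For every $K$, every $x\in U(K)$, and every $z\in K^{n^2}$ with $F\circ\gamma_{x,z}=0$, we have
\[ h(z)\ge c\cdot d\cdot h(x) \;. \]
\end{proposition}

The proof follows Siu's strategy for complex hyperbolicity \cite{siu,DMR}:
one constructs a negatively twisted jet differential by a Morse inequality, as Diverio did in \cite{diverio}, and differentiates it along a family of hypersurfaces.
This yields a Zariski open set of good hypersurfaces, which a priori has no $\FF_q$-point.
We therefore use a linear system whose dimension stays bounded as $d$ grows, and we let its coefficients be $Q$-th powers of random polynomials, where $Q>n$ is a power of the characteristic.
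Such coefficients are constant along jets but take random values at points of large degree.
This use of Frobenius is borrowed from Poonen's sieve \cite{poonen}.

In section~\ref{sect:aux}, we introduce the linear system and construct the jet differential.
In section~\ref{sect:diff}, we deduce a height inequality from it.
We prove Proposition~\ref{prop:height} in section~\ref{sect:sieve}, Theorem~\ref{thm:main} in section~\ref{sect:products}, and Theorem~\ref{thm:open} in section~\ref{sect:open}.

\section{An auxiliary polynomial}\label{sect:aux}

We fix an integer $D\ge3$, which will be chosen in terms of $Y$, and we put
\[ b=\left\lfloor\frac d{D+1}\right\rfloor \;,\qquad B=D\cdot b \;. \]
For large $d$, we have
\begin{equation}\label{eq:B}
n\le b\le d-B\le\frac dD \qquad\text{and}\qquad B-n\ge\frac d2 \;.
\end{equation}
Let $\varphi_1,\dots,\varphi_M$ be the following list of monomials in $x_1,\dots,x_m$.
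It starts with $1,x_1,\dots,x_1^n$, continues with the other monomials $x^J$ of degree $|J|\le n$, and ends with the monomials
\[ x^J\cdot x_i^{bt}\qquad(|J|\le n,\ 1\le i\le m,\ 1\le t\le D) \;, \]
ordered by increasing $t$.
They need not be linearly independent on $Y$.
Their number $M$ does not depend on $d$.

Fix a polynomial $F_0$ of degree at most $d$.
For $u\in\Aff^M$, we put $F_u=F_0+\sum u_j\varphi_j$ and consider
\begin{align*}
\Xcal&=\{(x,u)\in Y^\circ\times\Aff^M\mid F_u(x)=0\} \;,\\
Z&=\{(x,z,u)\in Y^\circ\times\Aff^{n^2}\times\Aff^M\mid F_u\circ\gamma_{x,z}=0\} \;.
\end{align*}
The pullbacks of $1,x_1,\dots,x_1^n$ under $\gamma_{x,z}$ form a basis of $L[s]/(s^{n+1})$.
Hence the $N$ equations of $Z$ can be solved uniquely for $u_1,\dots,u_N$, and
\[ Z\cong Y^\circ\times\Aff^{n^2}\times\Aff^{M-N} \]
is smooth and irreducible of dimension $\nu=n^2+M$, with \'etale coordinates
\begin{equation}\label{eq:coord}
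u_{N+1},\dots,u_M,\ x_1,\dots,x_N,\ z \;.
\end{equation}
Similarly, $\Xcal\cong Y^\circ\times\Aff^{M-1}$.

\begin{lemma}\label{lem:aux}
There exist $c_1>0$ depending only on $Y$, and an integer $A\ge1$ depending only on $Y$ and $D$, such that the following holds for all large $d$ and all $F_0$.
For some $W\ge1$, there is a polynomial $P\in k[x,z,u]$ of degrees at most $W$, $W$, $AW$ in $x$, $z$, $u$, which is non-zero on $Z$ and satisfies
\begin{equation}\label{eq:growth}
|P(x,z,u)|\le\left(\|x\|^{-c_1d}\cdot\|z\|\cdot\|u\|^A\right)^W
\end{equation}
at every point of $Z$ over a field $L\supset k$ with a non-archimedean absolute value that is trivial on $k$.
\end{lemma}

\begin{proof}
Let $\overline Z$ be the closure of $Z$ in $Y\times\PP^{n^2}\times\PP^M$, and let $H,\zeta,\xi$ be the three hyperplane classes.
We estimate two intersection numbers of the ample class $\alpha=H+\zeta+A\xi$.

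We first claim that
\begin{equation}\label{eq:deg}
\zeta^{n^2}\cdot\xi^M\cdot\overline Z\ge(d/2)^N \;.
\end{equation}
Replacing $F_u$ by $u_0F_0+\sum u_j\varphi_j$ in the definition of $Z$, we obtain a $\PP^{M-N}$-bundle $\widetilde Z$ over $Y^\circ\times\Aff^{n^2}$ which contains $Z$ as a dense open subset.
The left side of \eqref{eq:deg} is the degree of the projection $\widetilde Z\to\Aff^{n^2}\times\PP^M$.
The $n$-th finite difference of $t\mapsto\binom tn$ equals $1$, so $\binom{B+l}n\ne0$ in $k$ for some $0\le l\le n$.
For $a\in k^N$, the polynomial
\[ G=x_1^{B+l}+\sum_{j=0}^{n-1}x_1^jx_{j+2}^B-\sum_{j=0}^na_jx_1^j \]
is a linear combination of the $\varphi_j$ and gives a point $[G]\in\PP^M$.
The condition $G\circ\gamma_{x,0}=0$ consists of the equation
\[ \tbinom{B+l}n\cdot x_1^{B+l-n}=a_n \]
and, for each $j<n$, an equation expressing $x_{j+2}^B$ as a polynomial in $x_1$ and $x_{j+3},\dots,x_N$.
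These equations define a finite subscheme of $\Aff^N$ of length $(B+l-n)\cdot B^n\ge(d/2)^N$.
Each point of $\Aff^N$ solves them for exactly one $a$, so for general $a$ this subscheme lies in the open image of $Y^\circ$.
Thus the fibre of $\widetilde Z$ over $(0,[G])$ is finite of length at least $(d/2)^N$.
A morphism between smooth varieties of equal dimension is flat along a finite fibre, and \eqref{eq:deg} follows.
Since $H,\zeta,\xi$ are nef, we get
\begin{equation}\label{eq:lower}
\alpha^\nu\cdot\overline Z\ge\tbinom\nu M\cdot A^M\cdot(d/2)^N \;.
\end{equation}

Next, we multiply the equations of $Z$ by a fixed power of $\delta$.
They become $N$ sections of the class $\beta=(d+C)H+n\zeta+\xi$, and $\overline Z$ is a component of codimension $N$ of their common zero set.
Cutting by one section at a time and discarding the other components gives the B\'ezout inequality
\[ H\cdot\alpha^{\nu-1}\cdot\overline Z\le H\cdot\alpha^{\nu-1}\cdot\beta^N \;, \]
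where the right side is computed on $Y\times\PP^{n^2}\times\PP^M$.
It is a polynomial of degree at most $M$ in $A$, and of degree at most $n$ in $d$ because $H^{N+1}=0$.
Its coefficient of $A^M$ is
\[ \tbinom{\nu-1}M\int_{Y\times\PP^{n^2}}H\,(H+\zeta)^{n^2-1}\bigl((d+C)H+n\zeta\bigr)^N\le\tbinom{\nu-1}M\cdot C_1\cdot d^n \;. \]
Hence we can choose $A$, independently of $d$ and $F_0$, such that
\begin{equation}\label{eq:upper}
H\cdot\alpha^{\nu-1}\cdot\overline Z\le2\cdot\tbinom{\nu-1}M\cdot A^M\cdot C_1\cdot d^n \;.
\end{equation}

Siu's inequality says that a difference $\alpha-\alpha'$ of nef classes on a projective variety of dimension $\nu$ is big if $\alpha^\nu>\nu\cdot\alpha^{\nu-1}\cdot\alpha'$;
see \cite[Theorem~2.2.15]{lazarsfeld}, whose proof works in any characteristic.
We have $\nu\binom{\nu-1}M=n^2\binom\nu M$.
By \eqref{eq:lower} and \eqref{eq:upper}, the class $\alpha-\lambda H$ is therefore big on $\overline Z$ for
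\[ 0\le\lambda<2c_1d \;,\qquad\text{where}\quad c_1=\frac1{2^{N+2}\,n^2\,C_1} \;. \]
For large $d$, we can take an integer $\lambda\ge c_1d+1$ in this range.

Let $\sigma$ be a non-zero section of $W(\alpha-\lambda H)$ on $\overline Z$.
After replacing $\sigma$ by a power, every section of $W\alpha$ on $\overline Z$ comes from a trihomogeneous polynomial by Serre vanishing.
We apply this to $x_0^{\lambda W}\sigma$, where $x_0$ is the homogenizing coordinate of $\PP^m$, and let $P$ be the dehomogenization.
An $L$-point of $Z$ extends to a point of $\overline Z$ over the valuation ring of $L$.
The regularity of $\sigma$ at this point says that
\[ |P|\cdot\|x\|^{(\lambda-1)W}\cdot\|z\|^{-W}\cdot\|u\|^{-AW}\le1 \;. \qedhere \]
\end{proof}

We have no bound for $W$, and none will be needed.
From now on, we regard $P$ as a function on $Z$.
We single out an open subset of $\Xcal$ above which its order of vanishing is at most a constant times $W$.

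Let $\Xcal'\subset\Xcal$ be the open subset where $\partial_NF_u\ne0$.
It is non-empty because $x_N$ is one of the $\varphi_j$.
Let $Z'\subset Z$ be its preimage.
Over $\Xcal'$, the equations of $Z$ can be solved successively for $z_{N1},\dots,z_{Nn}$.
Giving $z_{ij}$ the weight $j$, we see that $z_{Nj}$ becomes a polynomial of degree at most $j$ in $z'=(z_{ij})_{i<N}$.
Therefore $Z'\cong\Xcal'\times\Aff^{n(n-1)}$, and
\[ P|_{Z'}=\sum_{|I|\le nW}p_I\cdot(z')^I \qquad\text{with } p_I\in\Ocal(\Xcal'_k) \;. \]
Let $\Ucal\subset\Xcal'_k$ be the dense open subset where some $p_I$ has a non-vanishing Hasse derivative of order at most $W$.

\begin{lemma}\label{lem:order}
Let $w$ be a point of $Z'$ over a field containing $k$.
\begin{enumerate}
\item\label{it:in} If $\ord_wP\le W$, then $w$ lies above $\Ucal$.
\item\label{it:out} If $w$ lies above $\Ucal$, then $\ord_wP\le N\cdot W$.
\end{enumerate}
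\end{lemma}

\begin{proof}
If $w$ does not lie above $\Ucal$, then all $p_I$ vanish to order greater than $W$, and so does $P$.
If $w$ lies above $\Ucal$, then some Hasse derivative of $P$ of order at most $W$ along $\Xcal'$ is non-zero on the fibre $\Aff^{n(n-1)}$ through $w$.
There it is a polynomial of degree at most $nW$, so it vanishes to order at most $nW$ at $w$.
\end{proof}

\section{Differentiating the auxiliary polynomial}\label{sect:diff}

At a $K$-point of $Z$ where $P\ne0$, the product formula turns \eqref{eq:growth} into a height inequality.
We now bound the loss in this inequality when $P$ vanishes.

\begin{lemma}\label{lem:diff}
If $P$ vanishes to order exactly $\mu$ at $(x,z,u)\in Z(K)$, then
\[ c_1d\cdot h(x)\le h(z)+A\cdot h(u)+\frac\mu W\cdot\left(\frac dD\cdot h(x)+C\cdot\bigl(h(x)+h(z)\bigr)\right) \;. \]
\end{lemma}

\begin{proof}
Expand $P$ at $(x,z,u)$ in the coordinates \eqref{eq:coord}.
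Order the monomials of degree $\mu$ lexicographically, with the variables decreasing in the order of \eqref{eq:coord}.
Let $\kappa\in K^\times$ be the coefficient of the largest one that occurs.
This coefficient does not change if we add to each variable a linear combination of later variables.
We bound $\kappa$ at each place $v$ of $K$ by constructing a polydisc in $Z$.
We drop $v$ from the notation for absolute values.

\emph{Step 1: moving the jet.}
Put $R_1=\max(\|x\|,\|z\|,|\delta(x)|^{-1})$.
There is an integer $C_0\ge1$ such that $R=R_1^{C_0}$ satisfies
\begin{equation}\label{eq:taylor}
|(\partial^Ix_i)(x)|\le R^{|I|}\qquad\text{for all $I\ne0$ and $1\le i\le m$.}
\end{equation}
Indeed, expand $G_{N+1},\dots,G_m$ at $x$ and multiply by the inverse of their Jacobian matrix.
This expresses the increments of $x_{N+1},\dots,x_m$ as polynomials in all increments, without constant terms and without linear terms in these last increments.
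The coefficients are bounded by $R_1^C=|\pi|^{-1}$ for some $\pi\in K_v$.
If we write the first $N$ increments as $\pi^2$ times new variables and the others as $\pi$ times new variables, the equations become integral, and so does their power series solution.
This gives \eqref{eq:taylor}.

Consider variables $T=(\theta_{N+1},\dots,\theta_M,\tau_1,\dots,\tau_N,\eta)$ corresponding to \eqref{eq:coord}.
For $r\in|K_v^\times|$ with $r\le1/R$, let $\Rcal_r$ be the ring of power series $\sum a_IT^I$ over $K_v$ whose Gauss norm
\[ \Bigl|\sum a_IT^I\Bigr|_r=\sup_I|a_I|\,r^{|I|} \]
is finite. This norm is multiplicative.
We extend it to a submultiplicative norm on $\Rcal_r[s]/(s^{n+1})$ by setting $|\sum e_js^j|_r=\max_j|e_j|_r\,R^{-2j}$.

Let $x(\tau)$ be the formal point of $Y^\circ$ obtained by adding $\tau$ to the first $N$ coordinates of $x$, and let $\gamma=\gamma_{x(\tau),z+\eta}$.
The first $N$ coordinates of $\gamma$ differ from those of $x$ by elements of norm at most $1/R$.
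By \eqref{eq:taylor}, we obtain
\begin{equation}\label{eq:close}
|x_i\circ\gamma-x_i|_r\le1\qquad(1\le i\le m) \;.
\end{equation}
Moreover, $s=x_1\circ\gamma-(x_1+\tau_1)$.
Hence every $E\in\Rcal_r[s]/(s^{n+1})$ can be written as
\begin{equation}\label{eq:division}
E=\sum_{l=0}^na_l\cdot(x_1\circ\gamma)^l\qquad\text{with } a_l\in\Rcal_r,\quad|a_l|_r\le R^{3n}\cdot|E|_r \;.
\end{equation}

\emph{Step 2: moving the hypersurface.}
We now take
\[ r=R^{-4n}\cdot\|x\|^{-(d-B)} \;. \]
By \eqref{eq:close}, we have $|F_u\circ\gamma|_{1/R}\le\|u\|\cdot\|x\|^d$.
Since $F_u\circ\gamma$ vanishes at $T=0$, it follows that
\[ |F_u\circ\gamma|_r\le r\cdot R\cdot\|u\|\cdot\|x\|^d \;. \]
If $\|x\|=1$, let $\chi=1$. Otherwise, let $\chi$ be the monomial $x_i^B$ for an index with $|x_i|=\|x\|$.
By \eqref{eq:close}, the element $\chi\circ\gamma$ has an inverse of norm at most $\|x\|^{-B}$.
Applying \eqref{eq:division} to the quotient, we get
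\[ F_u\circ\gamma=\sum_{l=0}^na_l\cdot(x_1^l\chi)\circ\gamma \;,\qquad|a_l|_r\le r\cdot R^{3n+1}\cdot\|u\|\cdot\|x\|^{d-B}\le\|u\| \;. \]
The $a_l$ depend only on $\tau$ and $\eta$, and they vanish at $T=0$.

For $j>N$, the construction of our list allows us to write $\varphi_j=\psi_j\chi_j$, where $\deg\psi_j\le b+n$ and where $\chi_j,x_1\chi_j,\dots,x_1^n\chi_j$ occur before $\varphi_j$ in the list.
We have $|\psi_j\circ\gamma|_r\le R^n\|x\|^{d-B}$ by \eqref{eq:B} and \eqref{eq:close}.
So \eqref{eq:division} gives
\[ \varphi_j\circ\gamma=\sum_{l=0}^na_{jl}\cdot(x_1^l\chi_j)\circ\gamma \;,\qquad|a_{jl}|_r\le1/r \;. \]
We define $u(T)\in\Rcal_r^M$ by reading off the coefficients of $\varphi_1,\dots,\varphi_M$ in
\[ F_{u(T)}=F_u-\sum_{l=0}^na_l\,x_1^l\chi+\sum_{j>N}\theta_j\cdot\Bigl(\varphi_j-\sum_{l=0}^na_{jl}\,x_1^l\chi_j\Bigr) \;. \]
Then $F_{u(T)}\circ\gamma=0$.
Thus $(x(\tau),z+\eta,u(T))$ is a point of $Z$ over the fraction field of $\Rcal_r$.
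With respect to the Gauss norm, it satisfies
\[ \|x(\tau)\|=\|x\| \;,\qquad\|z+\eta\|\le\|z\| \;,\qquad\|u(T)\|\le\|u\| \;. \]

\emph{Step 3: the product formula.}
For $j>N$, the linear part of $u_j(T)-u_j$ is $\theta_j$ plus a combination of later variables.
Hence $\kappa$ is the coefficient of a monomial of degree $\mu$ in $P(x(\tau),z+\eta,u(T))$.
Applying \eqref{eq:growth} to the Gauss norm, we find
\[ |\kappa|\cdot r^\mu\le\left(\|x\|^{-c_1d}\cdot\|z\|\cdot\|u\|^A\right)^W \;. \]
We take logarithms and sum over all places.
Since $h(\delta(x)^{-1})=h(\delta(x))\le C\cdot h(x)$, we have
\[ -\sum_v\log r_v\le(d-B)\cdot h(x)+C\cdot\bigl(h(x)+h(z)\bigr) \;. \]
The claim follows from $\sum_v\log|\kappa|_v=0$ and \eqref{eq:B}.
\end{proof}

As $c_1$ does not depend on $D$, we can now fix $D\ge\max(3,3N/c_1)$. This also fixes $M$ and $A$.

\begin{corollary}\label{cor:height}
There exists $c_2>0$ depending only on $Y$ such that for all large $d$ and all $F_0$,
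every point $(x,z,u)\in Z(K)$ with $(x,u)\in\Ucal(K)$ satisfies
\[ h(z)+A\cdot h(u)\ge c_2\cdot d\cdot h(x) \;. \]
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:order}\ref{it:out}, we have $\mu/W\le N$ in Lemma~\ref{lem:diff}.
As soon as $NC\le c_1d/3$, that lemma gives
\[ \tfrac13\,c_1d\cdot h(x)\le(1+NC)\cdot h(z)+A\cdot h(u) \;. \qedhere \]
\end{proof}

\section{Proof of Proposition~\ref{prop:height}}\label{sect:sieve}

In this section, the ground field is $\FF_q$.
Let $Q>n$ be a power of the characteristic.
We fix $\varepsilon>0$ so small that $e=\lfloor\varepsilon d\rfloor$ satisfies
\begin{equation}\label{eq:e}
Qe+n\le b\qquad\text{and}\qquad AQe\le\tfrac12\,c_2d
\end{equation}
for all large $d$.
We put $t=\lfloor e/2\rfloor$ and $\FF=\FF_{q^t}$.
Note that $|\FF|$ grows exponentially with $d$.

\begin{lemma}\label{lem:count}
For all large $d$ and every $F_0$ over $\FF_q$, at least $\frac12|\FF|^{M+n}$ points $(x,u)\in\Xcal(\FF)$ lie in $\Ucal$ and satisfy $\FF_q(x)=\FF$.
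\end{lemma}

\begin{proof}
All estimates in this proof are for $d\to\infty$ and are uniform in $F_0$ and $W$.
Since $Z\cong Y^\circ\times\Aff^{\nu-N}$, the Lang--Weil estimate \cite{LW} for $Y^\circ$ gives
\[ |Z(\FF)|=(1+o(1))\cdot|\FF|^\nu \;. \]
Only $o(|\FF|^\nu)$ of these points have $\FF_q(x)\ne\FF$.
The points outside $Z'$ have proportion $1/|\FF|$, because the equation $\partial_NF_u=0$ can be solved for the coordinate $u_j$ with $\varphi_j=x_N$.

Next we count the points where $\ord P>W$.
Using the coordinates $(x,\delta^{-1},z,u)$, we view $Z$ as a closed subvariety of an affine space.
By B\'ezout's inequality, it has degree $O(d^N)$, and the graph of $P$ on $Z$ has degree $O(d^NW)$.
Projecting this graph to the coordinates \eqref{eq:coord} and the value of $P$, we obtain an irreducible relation
\[ a_0+a_1P+a_2P^2+\dots=0 \;, \]
where the $a_i$ are polynomials on $\Aff^\nu_k$ of degree $O(d^NW)$.
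Here $a_0\ne0$ because $P\ne0$.
As $P$ divides $a_0$ on $Z$ and the map $Z\to\Aff^\nu$ is \'etale, the order of $P$ at a point is at most the order of $a_0$ at its image.
The Schwartz--Zippel lemma with multiplicities \cite{DKSS} states that every non-zero polynomial $a_0$ satisfies
\[ \sum_{w\in\FF^\nu}\ord_wa_0\le\deg a_0\cdot|\FF|^{\nu-1} \;. \]
The fibres of $Z\to\Aff^\nu$ have at most $\deg Y$ points.
So $\ord P>W$ holds at only $O(d^N|\FF|^{\nu-1})=o(|\FF|^\nu)$ points of $Z(\FF)$.

The remaining points, of which there are at least $\frac12|\FF|^\nu$, lie above $\Ucal$ by Lemma~\ref{lem:order}\ref{it:in}.
Each fibre of $Z'(\FF)\to\Xcal'(\FF)$ has $|\FF|^{n(n-1)}$ elements, and $\nu-n(n-1)=M+n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:height}]
We choose a polynomial $F_0$ of degree at most $d$ and polynomials $g_1,\dots,g_M$ of degree at most $e$ over $\FF_q$, uniformly and independently.
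By \eqref{eq:B} and \eqref{eq:e}, the polynomial
\[ F=F_0+\sum_{j=1}^Mg_j^Q\cdot\varphi_j \]
has degree at most $d$. It is uniformly distributed because $F_0$ is.
We condition on $F_0$ and take $P$ and $\Ucal$ as above, so that they do not depend on the $g_j$.
Put $u(x)=(g_1(x)^Q,\dots,g_M(x)^Q)$ and
\[ U=\{x\in(X_F\cap Y^\circ)_k\mid(x,u(x))\in\Ucal\} \;. \]

Let $x\in U(K)$ and suppose that $F\circ\gamma_{x,z}=0$.
Since $Q>n$, we have $g_j^Q\circ\gamma_{x,z}=g_j(x)^Q$, and thus $(x,z,u(x))\in Z(K)$.
Moreover, $h(u(x))\le Qe\cdot h(x)$.
Corollary~\ref{cor:height} and \eqref{eq:e} now give
\[ h(z)\ge\tfrac12\,c_2\cdot d\cdot h(x) \;. \]

It remains to bound the probability that $U$ is empty.
For $x\in Y^\circ(\FF)$ with $\FF_q(x)=\FF$, let $\pi_x$ be the proportion of $u\in\FF^M$ with $(x,u)\in\Ucal$.
From each Galois orbit of such points $x$, we pick one with maximal $\pi_x$.
By Lemma~\ref{lem:count}, the resulting set $\Sigma$ satisfies
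\[ \sum_{x\in\Sigma}\pi_x\ge\frac{|\FF|^n}{2t} \;. \]
Polynomials of degree at most $e$ surject onto the coordinate ring of every finite subscheme of $\Aff^m_{\FF_q}$ of degree at most $e+1$,
because their image grows strictly with the degree until it is the whole ring.
Since $2t\le e$, this applies to the union of two closed points of degree $t$.
Also, the $Q$-th power map is a bijection of $\FF$.
Therefore the vectors $u(x)$ for $x\in\Sigma$ are uniformly distributed in $\FF^M$ and pairwise independent.
So the events $x\in U$ have probabilities $\pi_x$ and are pairwise independent.
By Chebyshev's inequality, the probability that none of them occurs is at most
\[ \Bigl(\sum_{x\in\Sigma}\pi_x\Bigr)^{-1}\le2t\cdot q^{-nt} \;. \]
Since $t$ grows linearly with $d$, this is at most $q^{-cd}$ for a suitable $c>0$ and all large $d$.
\end{proof}

\section{Maps from a product of two curves}\label{sect:products}

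The coordinate $x_1$ plays a special role in the definition of $\gamma_{x,z}$.
All previous results also hold with any of $x_1,\dots,x_N$ in this role.

\begin{lemma}\label{lem:product}
Let $U\subset(X_F\cap Y^\circ)_k$ be open.
Let $f\colon\Gamma_1\times\Gamma_2\dashrightarrow(X_F)_k$ be a rational map from a product of two curves which depends on both variables and whose image meets $U$.
Put $K=k(\Gamma_1)$.
Then, after exchanging $x_1$ with one of $x_1,\dots,x_N$, there exist $x\in U(K)$ and $z\in K^{n^2}$ such that
\[ F\circ\gamma_{x,z}=0 \;,\qquad h(x)>0 \;,\qquad h(z)\le C\cdot h(x) \;. \]
\end{lemma}

\begin{proof}
We may assume that both curves are smooth and projective.
If the derivative of $f$ along $\Gamma_2$ vanishes identically, then $k$ has characteristic $p>0$ and the coordinates of $f$ lie in $K\cdot k(\Gamma_2)^p$.
So $f$ factors through the relative Frobenius of $\Gamma_2$.
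Factoring it out divides the degree of the non-constant map $(\Gamma_2)_K\to\PP^m_K$ by $p$.
After finitely many steps, the derivative along $\Gamma_2$ is non-zero.
Since $Y^\circ\to\Aff^N$ is \'etale, we may then assume that $x_1\circ f$ has non-zero derivative along $\Gamma_2$.

Write $f=(f_0:\dots:f_m)$, where the $f_i$ are sections of a line bundle with finitely many common zeros.
Let $y\in\Gamma_2(k)$ be general, with local parameter $\sigma$.
Then $\Gamma_1\times\{y\}$ avoids these common zeros, and the restriction of $f$ to it is a non-constant point $x\in U(K)$.
Expanding in $\sigma$, we get an arc
\[ x(\sigma)=x+x^{(1)}\sigma+x^{(2)}\sigma^2+\cdots \]
on $X_F$ over $K$, and the first coordinate $a$ of $x^{(1)}$ is non-zero.

At a place $v$ of $K$, we trivialize the line bundle near $(v,y)$.
The $f_i$ become power series in $\sigma$ with $v$-integral coefficients, and one of their constant terms is a unit.
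Hence the constant term of $f_0$ has absolute value $\|x\|_v^{-1}$.
Expanding $f_i/f_0$ shows that
\[ \|x^{(j)}\|_v\le\|x\|_v^{j+1} \;. \]
Therefore $h(x^{(j)})\le(j+1)\cdot h(x)$, and $h(a^{-1})=h(a)\le2\cdot h(x)$.

We reparametrize the arc by $s=x_1(\sigma)-x_1$.
Modulo $s^{n+1}$, it takes the form $\gamma_{x,z}$.
The entries of $z$ are universal polynomials in $a^{-1}$ and the coordinates of $x^{(1)},\dots,x^{(n)}$, so $h(z)\le C\cdot h(x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We apply Proposition~\ref{prop:height} with each of $x_1,\dots,x_N$ as the special coordinate.
For all $F$ outside a set of proportion at most $N\cdot q^{-cd}$, we obtain non-empty open subsets $U_1,\dots,U_N$ of $(X_F)_k$.
If $X_F$ is geometrically irreducible, their intersection $U$ is dense.
A map as in Lemma~\ref{lem:product} would give
\[ c\cdot d\cdot h(x)\le h(z)\le C\cdot h(x) \]
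with $h(x)>0$, which is impossible for large $d$.
Hence $X_F$ is product-free.
Decreasing $c$ absorbs the factor $N$.
\end{proof}

\begin{remark}
The exceptional set in Theorem~\ref{thm:main} cannot be omitted.
For $Y=\PP^{n+1}$, it contains the Fermat hypersurface in every degree prime to $q$ \cite{SK}.
\end{remark}

\section{A bound independent of the characteristic}\label{sect:open}

Over an algebraically closed field, we can take the coefficients $u_j$ to be constants.
Then the power $Q$, which makes the previous bounds depend on the characteristic, is not needed.

\begin{proof}[Proof of Theorem~\ref{thm:open}]
We take $Y=\PP^N$, $Y^\circ=\Aff^N$, and $\delta=1$.
All constants and lower bounds for $d$ in sections \ref{sect:aux} and \ref{sect:diff} and in Lemma~\ref{lem:product} then depend only on $n$.
We choose $d_0(n)$ so that these results apply for $d\ge d_0(n)$ and so that $c_2\cdot d_0(n)$ exceeds the constant of Lemma~\ref{lem:product}.

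Changing the special coordinate only reorders the list $\varphi_1,\dots,\varphi_M$.
For a given $F_0$, we therefore get $N$ dense open subsets $\Ucal_1,\dots,\Ucal_N$ of the same irreducible variety $\Xcal$.
Suppose that $u\in k^M$ is such that $X_{F_u}$ is irreducible and
\[ U=\{x\mid(x,u)\in\Ucal_1\cap\dots\cap\Ucal_N\} \]
is non-empty.
Since $h(u)=0$, Corollary~\ref{cor:height} and Lemma~\ref{lem:product} show that $X_{F_u}$ is product-free.

To see that such $F_u$ fill an open set, let $V$ be the affine space of all forms of degree $d$.
We apply Lemma~\ref{lem:aux} to the geometric generic point $F_0$ of $V$, once for each special coordinate.
The closures $\overline Z$, the sections $\sigma$, and the polynomials $P$ spread out over an irreducible variety $S$ with a dominant morphism to $V$.
After shrinking $S$, their specializations at all points of $S(k)$ satisfy the conclusion of Lemma~\ref{lem:aux}.
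The corresponding sets $\Ucal_1\cap\dots\cap\Ucal_N$ are defined by the non-vanishing of relative Hasse derivatives.
So they form a non-empty open subset of the universal hypersurface over $S\times\Aff^M$.
This subset is smooth over $S\times\Aff^M$, and thus its image there is open and dense.
The morphism $S\times\Aff^M\to V$ given by $F_u$ is dominant, so by Chevalley's theorem the image of this open set contains a dense open subset of $V$.
Intersecting with the locus of smooth hypersurfaces completes the proof.
\end{proof}

\begin{remark}
Some lower bound on the degree is necessary, since hypersurfaces of degree at most $n+1$ are uniruled.
Our argument does not reach all degrees $d\ge n+3$, for which smooth hypersurfaces are of general type.
In particular, it does not decide whether all quintic surfaces over $\overline{\FF}_p$ are dominated by products of curves, and it says nothing about K3 surfaces.
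\end{remark}

\end{document}
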